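\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\cO{\mathcal O}
\def\cD{\mathcal D}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\cG{\mathcal G}
\def\vol{\operatorname{vol}}
\def\Fix{\operatorname{Fix}}
\def\Mat{\operatorname{Mat}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Sec}[1]{\refstepcounter{section}\par\bigskip\noindent
\underline{\large\sf Section \thesection. \ #1}\par\nopagebreak\medskip}
\newcommand{\Sub}[1]{\par\medskip\noindent\underline{\sf #1}\par\nopagebreak\smallskip}
\begin{document}

\begin{center}
{\large\sf The Prime Number Theorem for Integral Matrices of a Given Determinant}

\medskip Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Nevo and Sarnak proved that for $n\ge3$ the matrices with prime entries are Zariski dense in the variety $\det x=m$ whenever $2^{n-1}\mid m$, and they conjectured an asymptotic formula for the number of such matrices. We prove this formula for every $n\ge4$, every $m\neq0$ and every norm, and also for orbits of congruence subgroups. For $n=3$ we determine the number up to a power of the logarithm. The main tool is an estimate for bilinear forms with arbitrary coefficients in the rows of an element of $SL_n(\bZ)$.
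\end{abstract}

\Sec{}
\Sub{1.A: \ Prime matrices of a given determinant.}

Let $m\ne0$, and write $V_{m,n}(\bZ)$ for the set of integral $n\times n$ matrices with determinant $m$. Such a matrix is called \emph{prime} if the absolute value of each of its $n^2$ entries is a prime number. Fix a norm $|\ |$ on $\Mat_n(\bR)$. Let $N_{m,n}(T)$ count the $x\in V_{m,n}(\bZ)$ with $|x|\le T$, and let $\pi_{m,n}(T)$ count the prime ones among them. It is known that $N_{m,n}(T)\sim cT^{n^2-n}$ with $c>0$ (see [D-R-S] and [N-S]).

Using the affine sieve, Nevo and Sarnak [N-S, Theorems 1.1, 1.2] showed that
\begin{equation}\label{upper}
\pi_{m,n}(T)\ll N_{m,n}(T)/(\log T)^{n^2},
\end{equation}
and obtained a lower bound of this order for almost primes. For $n\ge3$ they also showed that prime matrices are Zariski dense exactly when $2^{n-1}\mid m$ [N-S, Theorem 1.4]. That proof applies Vinogradov's method to one row, and it produces a power of $T$ smaller than the expected one. Their conjecture [N-S, (1.4)], applied to the product of the entries, says that the two sides of \eqref{upper} are asymptotically proportional.

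Horesh and Nevo [H-N] have since extended the Zariski density theorem to other varieties, and Kotsovolis and Woo [K-W] have counted the matrices whose \emph{determinant} is prime. The general results on forms in prime variables ([C-M], [L-Z], [D-Y]) need the codimension of the singular locus to be at least exponential in the degree. For the determinant this codimension is $4$. We know of no earlier lower bound for $\pi_{m,n}(T)$ with the correct power of $T$, for any $n\ge2$.

Let $\beta_p$ be the limit, as $T\to\infty$, of the proportion of the $x$ counted by $N_{m,n}(T)$ that have no entry divisible by $p$. Put
\[
\mathfrak S_{m,n}=\prod_p\beta_p\,(1-1/p)^{-n^2}.
\]
We will see that the limits exist and that the product converges absolutely.

\begin{Thm}\label{main}
Let $n\ge4$ and $m\ne0$. Then
\[
\pi_{m,n}(T)=\Big(\mathfrak S_{m,n}+O\Big(\frac{\log\log T}{\log T}\Big)\Big)\frac{N_{m,n}(T)}{(\log T)^{n^2}},
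\]
and $\mathfrak S_{m,n}>0$ if and only if $2^{n-1}\mid m$.
\end{Thm}

In the one remaining case of [N-S, Theorem 1.4] we obtain the correct exponent.

\begin{Thm}\label{three}
There is an absolute constant $C$ such that, for $m\neq0$ divisible by $4$ and $T$ large,
\[
T^6/(\log T)^{C}\ll\pi_{m,3}(T)\ll T^6/(\log T)^{9}.
\]
\end{Thm}

We do not prove the asymptotic formula for $n=3$. We have no result for $n=2$, or for the conjecture of [N-S] with a general polynomial.

\Sub{1.B: \ Prime points on orbits and bilinear forms.}

Theorem \ref{main} comes from a statement about single orbits. Let $\Gamma(\ell_0)$ be the principal congruence subgroup of level $\ell_0$ in $SL_n(\bZ)$, and let $\cO=\Gamma(\ell_0)A$ with $A\in V_{m,n}(\bZ)$. Let $N_\cO(T)$ count the $x\in\cO$ with $|x|\le T$. Let $\beta_p(\cO)$ be the proportion of matrices with no zero entry in the reduction of $\cO$ modulo $p$, and put $\mathfrak S(\cO)=\prod_p\beta_p(\cO)(1-1/p)^{-n^2}$. Set $\theta(k)=\log|k|$ if $|k|$ is prime, and $\theta(k)=0$ otherwise.

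\begin{Thm}\label{orbit}
For $n\ge4$ and every $B>0$,
\[
\sum_{x\in\cO,\ |x|\le T}\ \prod_{i,j}\theta(x_{ij})=\mathfrak S(\cO)N_\cO(T)+O\big(T^{n^2-n}(\log T)^{-B}\big).
\]
\end{Thm}

The step beyond the sieve is the next theorem, in which primes play no part. Write $\|\ \|$ for the Euclidean norm. For a function $a$ on integral $2\times n$ matrices, supported in $\|u\|\le T$, define
\[
\cD_Q(a)=T^{-2n}\sup\Big|\sum_{u\in\Omega,\ u\equiv u_0\ (\ell)}a(u)\Big|,
\]
the supremum being over convex sets $\Omega$, moduli $\ell\le Q$ and classes $u_0$.

\begin{Thm}\label{bil}
For $n\ge4$ there are $\delta,C>0$ with the following property. Let $T\geq2$ and $1\le Q\le T^\delta$. Let $a$ and $b$ be functions on integral $2\times n$ and $(n-2)\times n$ matrices, bounded by $1$ and supported on matrices of norm at most $T$. Then
\[
\sum_{\binom uv\in SL_n(\bZ)}a(u)b(v)\ll_n T^{n^2-n}(\log T)^C\big(Q^{-\delta}+Q^C\cD_Q(a)\big).
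\]
\end{Thm}

\noindent\underline{\bf Remarks}
\begin{enumerate}
\item[1)] By the congruence subgroup property, an orbit of any finite index subgroup of $SL_n(\bZ)$ is a finite disjoint union of sets $\cO$ as above. So for $n\geq4$ Theorem \ref{orbit} is an asymptotic form of [N-S, Theorem 5.2].
\item[2)] The implied constants in Theorems \ref{main}--\ref{orbit} depend on the fixed data, and are ineffective because of the Siegel--Walfisz theorem.
\end{enumerate}

Theorem \ref{bil} reduces to the case $n=4$. There Cauchy's inequality leads one to count the planes that complete both $u$ and $u'$ to a basis of $\bZ^4$. These planes correspond to the points of a coset of a congruence subgroup of $SL_2(\bZ)$ in a certain region. The expected number of points is bounded, so there can be no asymptotic formula. We therefore apply Cauchy's inequality in a way that forces the Pl\"ucker vectors of $u$ and $u'$ to be congruent modulo an auxiliary prime $r$. The expected number becomes about $r$, and Section 3 shows that it is attained in almost all cosets. Degenerate pairs $u,u'$ are dealt with in Section 2. For $n=3$ a typical $u$ has only boundedly many completions, and this method does not apply.

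Several ingredients have antecedents. The auxiliary modulus is reminiscent of the $q$-analogue of van der Corput's method. Section 3 adapts the counting argument of Sarnak and Xue [S-X], and its combination with the spectral gap in Sarnak's optimal lifting theorem ([Sa], [G-K]); see also [G-M]. It also uses the wavefront lemma of [E-M]. Green [Gr] used a spectral gap to treat another borderline bilinear problem in primes. Lemma \ref{lines} is a case of ``Schinzel's hypothesis on average'' ([S-S], [B-S-T]), proved here in the ranges we need.

\Sec{Counting by Volume}

Put $G_n=SL_n(\bR)$ and $\Gamma_n=SL_n(\bZ)$, and normalize Haar measure so that $\Gamma_n$ has covolume $1$. The letters $\delta$ and $C$ denote positive constants which may change from line to line. We use two standard facts.
\begin{enumerate}
\item[(F$_1$)] Let $O$ be a small fixed neighbourhood of the identity. The sets $\gamma O$, $\gamma\in\Gamma_n$, are disjoint, so $\#(\Gamma_n\cap\Omega)\ll\vol(\Omega O)$ for any $\Omega$. The same holds with $O$ on the left.
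\item[(F$_2$)] If a lattice $L$ of rank $k$ has $k$ independent vectors of length $O(T)$, then a ball of radius $T$ contains $\ll T^k/\operatorname{covol}L$ points of any translate of $L$.
\end{enumerate}

\Sub{2.1 \ Completing rows}

\begin{Lem}\label{comp}
Consider the $\gamma\in\Gamma_n$ with $\|\gamma\|\le T$.

{\rm(i)} Given $0\neq\zeta\in\bR^n$ and $t>0$, there are $\ll tT^{n^2-n}$ of them with $\|\gamma^{-1}\zeta\|\le t\|\zeta\|T^{n-1}$. In particular their total number is $\ll T^{n^2-n}$.

{\rm(ii)} Given $k<n$ and a set $\mathcal E$ of at most $\epsilon T^{kn}$ integral $k\times n$ matrices, there are $\ll\epsilon^{1/2}T^{n^2-n}$ of them in which $k$ specified rows form an element of $\mathcal E$.
\end{Lem}

\begin{proof}
(i) By (F$_1$) it is enough to bound the corresponding volume, and after a rotation $\zeta=e_1$. If $x\in G_n$ has rows $x_i$, then $\|x^{-1}e_1\|=\|x_2\wedge\dots\wedge x_n\|=:c$. Integrating over $x_1$ gives $O(T^{n-1}/c)$. Now $c$ is the product of the distances of $x_2,\dots,x_n$ from the spans of their predecessors. For random points of the unit ball, these distances are at most $s$ with conditional probabilities $O(s^n),\dots,O(s^2)$. So $c\le s$ has probability $O(s^2)$, and the integral of $1/c$ over $c\le t$ is $O(t)$. Rescaling gives (i).

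(ii) We may take $k=n-1$. By (i) we may discard those $\gamma$ whose specified rows span a lattice of covolume at most $\epsilon^{1/2}T^{n-1}$. By (F$_2$) the other elements of $\mathcal E$ have $O(\epsilon^{-1/2})$ completions each.
\end{proof}

For a $2\times4$ matrix $u$ with rows $u_1,u_2$, put $c(u)=u_1\wedge u_2$. We call an integral $u$ \emph{primitive} if $c(u)$ is primitive.

\begin{Lem}\label{mult}
There are $\ll T^8$ pairs of primitive $2\times4$ matrices $v,v'$ of norm at most $T$ with $c(v)=c(v')$.
\end{Lem}

\begin{proof}
We have $v'=hv$ with $h\in\Gamma_2$. The columns of $v$ lie in the symmetric convex set $\{\|y\|\le T,\ \|hy\|\le T\}$, which has area $\ll T^2/\|h\|$ and contains two independent integral points. So there are $\ll(T^2/\|h\|)^4$ choices of $v$. Finally $\sum_h\|h\|^{-4}$ converges.
\end{proof}

\Sub{2.2 \ Degenerate triples}

For an alternating $4\times4$ matrix $\omega$ put $\omega(u)=u_1\omega u_2^t$. Define $\omega_v$ by $\omega_v(u)=\det\binom uv$; its entries are, up to sign, the coordinates of $c(v)$. A \emph{triple} is $(u,u',\omega)$, with $\omega$ of rank $2$ and $\omega(u)=\omega(u')=1$. We always write
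\[
U=\binom u{u'},\qquad q=\det U .
\]
Let $\cR(T)$ be the set of real triples with $\|u\|,\|u'\|\le T$ and $\|\omega\|\le T^2$.

In an integral triple, $\bZ^4$ is the direct sum of the row lattice of $u$ and the radical of $\omega$. So $\omega=\omega_v$ with $\binom uv\in\Gamma_4$, and
\begin{equation}\label{param}
u'=h(u+Ev),\qquad h\in\Gamma_2,\quad E\in\Mat_2(\bZ),\quad q=\det E .
\end{equation}
Expanding $c(u')=c(u+Ev)$ shows that $c(u')\equiv c(u)\pmod r$ if and only if $r\mid E$.

\begin{Lem}\label{smallq}
For $r\ge1$ and $\eta>0$, the number of integral triples in $\cR(T)$ with $c(u)\equiv c(u')\pmod r$ and $0<|q|\le\eta T^4$ is $\ll\eta^{1/2}r^{-4}T^{16}$.
\end{Lem}

\begin{proof}
Let $(x,h)\in G_4\times G_2$ send $(u,u',\omega)$ to $(ux,\,hu'x,\,x^{-1}\omega (x^{-1})^t)$. By the real analogue of \eqref{param}, the real triples with a given $q\ne0$ form a principal homogeneous space. Let $\nu_q$ be Haar measure on it. Changing $v$ multiplies $E$ on the right by an element of $\Gamma_2$. Hence the integral triples with given $q$ and with $r\mid E$ lie in at most $\sigma(|q|/r^2)$ orbits of $\Gamma_4\times\Gamma_2$, where $\sigma$ is the sum of divisors. By (F$_1$), each orbit has $\ll\nu_q(\cR(4T))$ points in $\cR(T)$. We will show that
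\begin{equation}\label{nuq}
\nu_q(\cR(4T))\ll T^{14}|q|^{-3/2}.
\end{equation}
The lemma follows by writing $|q|=r^2k$ and summing over $k\le\eta T^4/r^2$.

With $\delta_0$ the Dirac mass and $\operatorname{Pf}$ the Pfaffian, consider the invariant measure
\[
d\nu=\delta_0(\operatorname{Pf}\omega)\,\delta_0(\omega(u)-1)\,\delta_0(\omega(u')-1)\,du\,du'\,d\omega
\]
on all triples. The scaling $(u,u',\omega)\mapsto(\lambda u,\lambda u',\lambda^{-2}\omega)$ commutes with the action, multiplies $q$ by $\lambda^4$, and multiplies $\nu$ by $\lambda^8$. So for each sign of $q$, $d\nu$ is a positive constant times $|q|\,dq\,d\nu_q$. Also $\nu_q(\cR(4T))\le\nu_{q'}(\cR(8T))$ when $1\le q'/q\le2$. Thus \eqref{nuq} follows from
\begin{equation}\label{nu}
\nu\big(\cR(T)\cap\{|\det U|\le\epsilon T^4\}\big)\ll\epsilon^{1/2}T^{16}.
\end{equation}

To prove this, rotate $\omega$ to $t\,e_1\wedge e_2$, where $0<t\le T^2$; the radial measure is $t^3dt$. Write $u=T(M,Z)$ and $u'=T(M',Z')$ in $2\times2$ blocks. The left side of \eqref{nu} is then $\ll T^{12}\int_0^{T^2}t\,dt$ times the supremum over $s$ of
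\[
\int\delta_0(\det M-s)\,\delta_0(\det M'-s)\,dM\,dM'\,dZ\,dZ',
\]
taken over bounded blocks with $|\det(U/T)|\le\epsilon$. Let $y,y'$ be the first rows of $M,M'$. The determinant is affine in each of $Z_{21}$ and $Z'_{22}$, and their product has coefficient $\pm y\wedge y'$. So the integral over $Z,Z'$ is $\ll(\epsilon/|y\wedge y'|)^{1/2}$. The second rows of $M,M'$ contribute $\ll\|y\|^{-1}\|y'\|^{-1}$. The remaining integral over $y,y'$ converges.
\end{proof}

\begin{Lem}\label{zeroq}
As $(u,u',\omega)$ runs over the integral triples in $\cR(T)$ with $q=0$, the data $(c(u),c(u'),\omega)$ take $\ll T^{14}(\log T)^3$ values.
\end{Lem}

\begin{proof}
Put $Y=T^2$. Since $\det E=0$, there are bases $e,f$ and $v_1,v_2$ of the row lattices of $u$ and $v$ with
\[
c(u)=e\wedge f,\qquad c(v)=v_1\wedge v_2,\qquad c(u')=c(u)+j\,e\wedge v_2,\quad j\in\bZ .
\]
We may assume that $Z:=\|e\wedge v_2\|\ll Y$. This is automatic if $j\ne0$, and if $j=0$ we take $e$ and $v_2$ to be shortest vectors.

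Let $L=\bZ e+\bZ v_2$, a primitive lattice of covolume $Z$, and let $\lambda$ be its minimum. Bars will denote orthogonal projection onto $L^\perp$. Then $\bar f,\bar v_1$ is a basis of the projection of $\bZ^4$, whose minimum is at least $1/Z$. Moreover $\|e\|\|\bar f\|\le Y$ and $\|v_2\|\|\bar v_1\|\le Y$. Given $e,v_2,\bar f,\bar v_1$, each of $c(u)$, $c(v)$, $c(u')$ is determined up to an integral multiple of $e\wedge v_2$. This leaves $\ll(Y/Z)^3$ possibilities.

A plane lattice with minimum at least $\lambda_0$ has $\ll R_1R_2/\lambda_0^2$ bases $x,y$ with $\|x\|\le R_1$, $\|y\|\le R_2$. Indeed, if $R_1\le R_2$ then each $x$ has $\ll R_2/\|x\|$ partners, and $\sum1/\|x\|\ll R_1/\lambda_0^2$. Splitting $\|e\|$ and $\|v_2\|$, which lie between $1$ and $O(Y^2)$, into dyadic ranges, we find that a given $L$ has $\ll(\log Y)^2Y^2Z^2\lambda^{-2}$ choices of $(e,v_2,\bar f,\bar v_1)$. So the total is
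\[
\ll Y^5(\log Y)^2\sum_LZ^{-1}\lambda^{-2}.
\]
A lattice $L$ with $Z\le Z_0$ has a shortest vector $x$ with $\|x\|\ll Z_0^{1/2}$. By (F$_2$), applied to the projection of $\bZ^4$ orthogonal to $x$, each $x$ belongs to $\ll Z_0^3\|x\|^{-2}$ such lattices. Hence $\sum_{Z\le Z_0}\lambda^{-2}\ll Z_0^3\log2Z_0$, and the total is $\ll Y^7(\log Y)^3$.
\end{proof}

\Sec{Lattice Point Count in Almost All Cosets}

Let $d\mid N$, and let $\phi_0:\bZ^2\to\bZ/d\times\bZ/N$ be the reduction map on column vectors. Let $\cX=\cX_{d,N}$ be its orbit under $\phi\mapsto\phi h$, $h\in\Gamma_2$. The elements of $\cX$ are the pairs of rows $(\phi_1\bmod d,\ \phi_2\bmod N)$ with $\phi_2$ primitive and $\det\binom{\phi_1}{\phi_2}\equiv1\pmod d$. The stabilizer $\Delta$ of $\phi_0$ is a congruence subgroup, of index
\begin{equation}\label{index}
V=|\cX|=dN^2\prod_{p\mid N}(1-p^{-2}).
\end{equation}

\begin{Prop}\label{var}
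There is an absolute $\delta>0$ with the following property. Let $\Psi$ be a function on $\Mat_2(\bR)$, supported in $\|y\|\le1$, with Lipschitz constant at most $1$. Then for $X\ge2$,
\[
\sum_{\phi,\phi'\in\cX}\Big|\sum_{\substack{h\in\Gamma_2\\ \phi'h=\phi}}\Psi(h/X)-\frac1V\int_{G_2}\Psi(y/X)\,dy\Big|\ll VX^2\Big(\frac V{X^2}\Big)^\delta(\log2V)^3,
\]
with an absolute implied constant.
\end{Prop}

The trivial bound is $VX^2$. It is essential that we gain as soon as $X^2/V$ exceeds a power of $\log V$.

\Sub{3.1 \ Fixed points}

\begin{Lem}\label{fix}
Let $\Fix(h)$ be the number of fixed points of $h$ in $\cX$. For $R\ge2$,
\[
\sum_{h\in\Gamma_2,\ \|h\|\le R}\frac{\Fix(h)}{\|h\|}\ll(V+R)(\log R)^5 .
\]
\end{Lem}

\begin{proof}
The identity contributes $O(V)$. Suppose that $h\ne I$ has a fixed point, and let $k$ be the greatest common divisor of $N$ and the entries of $h-I$. Then $d\mid k$ and $k\ll R$. The left kernel of $h-I$ modulo $N$ contains a primitive vector, so $kN$ divides $\det(h-I)=2-\operatorname{tr}h$. This kernel has at most $kN$ elements, so $\Fix(h)\le dkN$.

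Write $h_{11}=1+k\alpha$ and $\operatorname{tr}h=2+kNj$. Then
\[
(h_{12}/k)(h_{21}/k)=-\alpha^2+(N/k)j(1+k\alpha).
\]
A monic quadratic has at most $2p^{\lfloor e/2\rfloor}$ roots modulo $p^e$. So for each $j$, the number of pairs $(\alpha,h_{12})$ with $h_{12}\neq0$ is
\[
\ll\frac Rk\prod_{p\le R}\Big(1+\frac4p+O(p^{-2})\Big)\ll\frac Rk(\log R)^4 .
\]
There are $\ll1+R/(kN)$ values of $j$, and $\ll R/k$ matrices with $h_{12}=0$. Hence
\[
\sum_{h\ne I,\ \|h\|\le R}\Fix(h)\ll(\log R)^4\sum_{d\mid k\mid N,\ k\ll R}\Big(dNR+\frac{dR^2}k\Big)\ll VR(\log R)^4+R^2(\log R)^5 .
\]
Dyadic summation finishes the proof.
\end{proof}

\Sub{3.2 \ Spectral estimates}

Let $\pi$ be the right regular representation of $G_2$ on $L^2(\Delta\backslash G_2)$, a space of total volume $V$. Put $\mathcal S(\xi)=\|\xi\|_2+\|W\xi\|_2$, where $W$ is the generator of $SO(2)$. Selberg's bound $\lambda_1\ge3/16$ [Se] and the estimates for matrix coefficients in [C-H-H] give, uniformly in the congruence subgroup $\Delta$,
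\begin{equation}\label{mix}
\Big|\langle\pi(y)\xi,\zeta\rangle-\frac1V\int\xi\int\bar\zeta\,\Big|\ll\|y\|^{-1/3}\mathcal S(\xi)\mathcal S(\zeta).
\end{equation}

\begin{proof}[Proof of Proposition \ref{var}]
We may assume that $X^2\geq V$. For small $\kappa>0$, let $\chi_\kappa\ge0$ be a smooth function on $G_2$ of integral $1$, supported in $O_\kappa=\{\|g-I\|\le\kappa\}$, with $\chi_\kappa\ll\kappa^{-3}$ and first derivatives $\ll\kappa^{-4}$. Define
\[
f_\phi(x)=\sum_{g\in\Gamma_2,\ \phi_0g=\phi}\chi_\kappa(g^{-1}x),\qquad M_{\phi,\phi'}(y)=\langle\pi(y)f_\phi,f_{\phi'}\rangle .
\]
The $f_\phi$ are functions on $\Delta\backslash G_2$ of integral $1$, with disjoint supports. Unfolding gives
\[
\int\Psi(y/X)M_{\phi,\phi'}(y)\,dy=\sum_{\phi'h=\phi}\iint\chi_\kappa(o)\chi_\kappa(o')\Psi(o'^{-1}ho/X)\,do\,do' .
\]
Replacing $o'^{-1}ho$ by $h$ on the right produces errors whose sum over $\phi,\phi'$ is $O(\kappa VX^2)$. It is therefore enough to prove
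\begin{equation}\label{goal}
\frac1V\sum_{\phi,\phi'}\Big|M_{\phi,\phi'}(y)-\frac1V\Big|\ll\kappa+\kappa^{-C}\Big(\frac V{\|y\|^2}\Big)^{1/6}(\log2V)^3 ;
\end{equation}
we then integrate over $\|y\|\le X$ and take $\kappa$ to be a small power of $V/X^2$.

For any functions $F_\phi,F'_\phi$ we have
\begin{equation}\label{triv}
\frac1V\sum_{\phi,\phi'}|\langle\pi(y)F_\phi,F'_{\phi'}\rangle|\le\Big\|\sum_\phi|F_\phi|\Big\|_\infty\Big\|\sum_\phi|F'_\phi|\Big\|_\infty .
\end{equation}
This proves \eqref{goal} when $\|y\|^2\le2V$. Otherwise write $y=k'a_sa_tk$, with $k,k'\in SO(2)$, $a_t=\operatorname{diag}(t,1/t)$, $t=V^{1/2}$ and $1\le s\asymp\|y\|/t$.

Put $\kappa'=\kappa^8$. Factor $o\in O_{\kappa'}$ into lower unipotent, diagonal and upper unipotent parts. Moving the first two past $a_s$ and the last past $a_t$ shows that $k'a_s\,o\,a_tk=o_1yo_2$, with $o_1,o_2\in O_{C\kappa'}$. By \eqref{triv}, at a cost $O(\kappa'\kappa^{-7})=O(\kappa)$ in \eqref{goal}, we may replace $M_{\phi,\phi'}(y)$ by
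\[
M'_{\phi,\phi'}=\langle\pi(a_s)\xi_\phi,\pi(k')^{-1}f_{\phi'}\rangle,\qquad
\xi_\phi(x)=\int\chi_{\kappa'}(o)f_\phi(xoa_tk)\,do .
\]
Apply \eqref{mix} with $\zeta$ an arbitrary linear combination of the disjointly supported functions $\pi(k')^{-1}f_{\phi'}$. By duality,
\begin{equation}\label{dual}
\sum_{\phi'}|M'_{\phi,\phi'}-1/V|^2\ll\kappa^{-C}s^{-2/3}\mathcal S(\xi_\phi)^2 .
\end{equation}

For $z\in G_2$, the set of $o\in O_1$ with $zoa_tk\in O_1$ is empty unless $z$ lies in $\mathcal B=\{\|z\|\le Ct\}$. Its volume is $\ll t^{-2}$, because for any two of its elements $o_1,o_2$ the lower left entry of $o_1^{-1}o_2$ is $O(t^{-2})$. Therefore
\[
|\xi_\phi(x)|+|W\xi_\phi(x)|\ll\kappa^{-C}t^{-2}\sum_{\phi_0g=\phi}1_{\mathcal B}(g^{-1}x).
\]
Next, $\vol(\mathcal B\cap h\mathcal B)$ vanishes unless $\|h\|\ll t^2$, and it is $\ll t^2/\|h\|$. To see this, take $h$ diagonal, so that one row of the variable has norm $\ll t/\|h\|$ and the other $\ll t$. Squaring and unfolding, we obtain from Lemma \ref{fix}
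\[
\sum_\phi\mathcal S(\xi_\phi)^2\ll\kappa^{-C}t^{-2}\sum_{\|h\|\ll t^2}\frac{\Fix(h)}{\|h\|}\ll\kappa^{-C}(\log2V)^5 .
\]
With \eqref{dual} and Cauchy's inequality this gives \eqref{goal}.
\end{proof}

\Sec{The Bilinear Estimate}

We now prove Theorem \ref{bil}. Let $S$ be the sum in question. By Lemma \ref{comp} we may assume that $Q$ is large. Until \S4.4 we take $n=4$.

\Sub{4.1 \ Cauchy's inequality with an auxiliary modulus}

There are $\ll T^{8-1/5}$ matrices $u$ with $\|u\|\le T$ and $\|c(u)\|<T^{7/4}$, as one sees from a single minor. Setting $a(u)=0$ for these changes $S$ by $O(T^{12-1/10})$, by Lemma \ref{comp}, and changes $\cD_Q(a)$ by $O(T^{-1/5})$. Both changes are acceptable since $Q\le T^\delta$. By (F$_2$), each value of $c(u)$ now comes from $O(T^{1/2})$ primitive $u$ in the support of $a$.

Choose a prime $r$ with $\frac12Q^{1/111}\le r\le Q^{1/111}$. Put $H=r^5$, and let $\eta$ be a small negative power of $r$, to be fixed in \S4.3. Write $u\sim u'$ for $c(u)\equiv c(u')\pmod r$. Fix a smooth function $0\le\psi\le1$ on alternating matrices, equal to $1$ on $\|\omega\|\le1$ and supported in $\|\omega\|\le2$.

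Group the terms of $S$ according to $\omega=\omega_v$ and the class of $c(u)$ modulo $r$. By \eqref{param}, at most $r^4$ classes occur for each $\omega$. Cauchy's inequality and Lemma \ref{mult} give
\begin{equation}\label{cs}
|S|^2\ll r^4T^8\sum_{u\sim u'}a(u)\overline{a(u')}K(U),\qquad K(U)=\sum_\omega\psi(\omega/T^2),
\end{equation}
where the last sum is over all $\omega$ that make $(u,u',\omega)$ an integral triple.

Let $\rho(U)=\rho_0(|q|/\eta T^4)$, where $0\le\rho_0\le1$ is a fixed Lipschitz function, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. By Lemmas \ref{smallq} and \ref{zeroq}, inserting $\rho(U)$ changes the sum over $u\sim u'$ by
\begin{equation}\label{e1}
O\big(\eta^{1/2}r^{-4}T^{16}+T^{15}(\log T)^3\big).
\end{equation}
After this, $U$ is confined to the set $\cG$ of integral matrices with $\|u\|,\|u'\|\le T$ and $|q|\ge\eta T^4$. By (F$_2$), each column lattice $U\bZ^4$ comes from $O(\eta^{-4})$ elements of $\cG$.

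\Sub{4.2 \ Congruential analysis}

Let $d\mid N$ be the two largest elementary divisors of $U\in\cG$. We have $K(U)=0$ unless $u$ and $u'$ are primitive, so assume that they are. Put $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The integral $\omega$ of rank $2$ with $\omega(u)=1$ correspond bijectively to the integral $4\times2$ matrices $\Xi$ with $u\Xi=I$, by $\omega=\Xi J\Xi^t$. Here $\Xi$ gives the projection onto the row lattice of $u$ along the radical. With $h=u'\Xi$ we have $\omega(u')=\det h$. Therefore
\[
K(U)=\sum_h\psi(\omega_U(h)/T^2),\qquad
\omega_U(h)=U^{-1}\begin{pmatrix}J&Jh^t\\hJ&J\end{pmatrix}(U^{-1})^t,
\]
the sum being over the $h\in\Gamma_2$ for which the columns of $\binom Ih$ lie in $U\bZ^4$.

Complete $u$ to $\binom u{v_0}\in\Gamma_4$ and write $u'=h_0u+E_0v_0$. The elementary divisors of $E_0$ are $d$ and $N$, so $dN=|q|$. There is a $\phi'\in\cX_{d,N}$ with kernel $E_0\bZ^2$. For any such $\phi'$, and $\phi=\phi'h_0$,
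\begin{equation}\label{lat}
U\bZ^4=\{(y,y')\in\bZ^2\times\bZ^2:\ \phi'y'=\phi y\}.
\end{equation}
The condition on $h$ is thus $\phi'h=\phi$. Since $u'$ is primitive, $\phi$ is surjective. So a solution $h$ exists if and only if $\det h_0\equiv1\pmod d$. As $d\mid E_0$, this is the same as $c(u')\equiv c(u)\pmod d$.

Call $U$ \emph{soluble} if $u,u'$ are primitive and this last congruence holds. If $U$ is soluble and $u\sim u'$, then $r\mid d$ by \eqref{param}. In view of \eqref{index}, the expected value of $\rho(U)K(U)$ is $\mathfrak s(U)\mathcal I(U)$, where
\[
\mathfrak s(U)=1_{U\text{ soluble}}\cdot d\prod_{p\mid q}(1-p^{-2})^{-1},\qquad
\mathcal I(U)=\frac{\rho(U)}{q^2}\int_{G_2}\psi(\omega_U(y)/T^2)\,dy .
\]

\begin{Lem}\label{err}
For an absolute $\delta_1\in(0,1)$,
\[
\sum_{U\in\cG,\ u\sim u'}|\rho(U)K(U)-\mathfrak s(U)\mathcal I(U)|\ll\eta^{-16}r^{-4-\delta_1}T^{16}(\log T)^3 .
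\]
\end{Lem}

\begin{proof}
Only soluble $U$ contribute. Put $X=4T^4$ and $\Psi_U(y)=\psi(\omega_U(Xy)/T^2)$ for $y\in\Mat_2(\bR)$. Since $hJ=u'\omega_U(h)u^t$, this function is supported in $\|y\|\le\frac12$. Since $\|U^{-1}\|\ll(\eta T)^{-1}$, its derivatives of order $j$ are $O(\eta^{-2j})$. Expanding in a Fourier series on $[-1,1]^4$ and multiplying by a fixed cutoff, we get
\[
\Psi_U=\sum_{\xi\in\bZ^4}c_\xi(U)\Psi^{(\xi)},\qquad c_\xi(U)\ll\eta^{-12}(1+\|\xi\|)^{-5},
\]
where the $\Psi^{(\xi)}$ do not depend on $U$ and satisfy the hypotheses of Proposition \ref{var}. For each $\xi$, the error in counting $h$ with the weight $\Psi^{(\xi)}(h/X)$ depends only on the lattice $U\bZ^4$. So, losing a factor $\eta^{-16}$ in all, we may fix $\xi$ and sum over lattices instead of matrices.

Fix $d$ and $N$. The kernels of the elements of $\cX$ are permuted transitively by $\Gamma_2$, and there are at most $\sigma(N/d)$ of them. Hence each of our lattices has the form \eqref{lat} for at least $V/\sigma(N/d)$ pairs $(\phi,\phi')\in\cX^2$. Also $V\le q^2/d\le X^2/r$. By Proposition \ref{var}, the lattices with these $d,N$ contribute
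\[
\ll\sigma(N/d)\,T^8r^{-\delta_1}(\log T)^3 .
\]
Finally $N/d=|q|/d^2\le T^4/d^2$, and
\[
\sum_{d\equiv0\ (r)}\ \sum_{k\le T^4/d^2}\sigma(k)\ll T^8r^{-4}.\qedhere
\]
\end{proof}

\Sub{4.3 \ The main term}

It remains to show that $\mathfrak s\mathcal I$ has too simple a structure to correlate with $a(u)\overline{a(u')}$. On real matrices with $\|U\|\ll T$, the function $\mathcal I$ is $O(\eta^{-2})$ and has Lipschitz constant $O(\eta^{-3}/T)$. This follows by differentiating under the integral, whose support has volume $O(T^8)$. On $\cG$ we have $\mathfrak s=F_1F_2F_3F_4$, where
\begin{align*}
F_1&=\sum_{k\mid c(u)-c(u'),\ kl\mid d}k\,\mu(l),& F_2&=\sum_{k\mid c(u)}\mu(k),\\
F_3&=\sum_{k\mid c(u')}\mu(k),& F_4&=\sum_{k\mid q}\mu^2(k)\prod_{p\mid k}\frac1{p^2-1}.
\end{align*}
The factors $F_2,F_3,F_4$ are bounded. Each term is periodic in $U$, modulo $kl$ in $F_1$ and modulo $k$ in the others.

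We claim that deleting the terms of modulus greater than $P$ from any one $F_i$ changes it by $O(\eta^{-4}T^{16}/P)$ in $\ell^1(\cG)$. For $F_4$ this is clear. For the others, note that a lattice of index $i$ in $\bZ^4$ has $\ll(T^4/i)^4$ sublattices whose index in $\bZ^4$ is at most $T^4$. If $k\mid d$, then $U\bZ^4$ lies in one of the $O(k^{4+\epsilon})$ lattices with quotient $(\bZ/k)^2$. So this happens for $\ll\eta^{-4}T^{16}k^{-4+\epsilon}$ elements of $\cG$. If $k$ is squarefree and divides $c(u)$, then some primitive combination of the rows of $u$ vanishes modulo $k$, and $U\bZ^4$ lies in one of $\sigma(k)$ lattices of index $k$. So this happens for $\ll\eta^{-4}T^{16}k^{-3+\epsilon}$ elements. The claim follows by summation.

Truncate $F_1,F_2,F_3,F_4$ in turn at $H,H^3,H^6,H^{12}$. The truncated factors are $O(H^2)$, $O(H^3)$, $O(H^6)$, $O(1)$. So each step changes the product by $O(\eta^{-4}T^{16}/H)$ in $\ell^1(\cG)$, and the resulting function $\mathfrak s^*$ is $O(H^{11})$. Moreover $\mathfrak s^*1_{u\sim u'}$ is a linear combination of indicator functions of residue classes of $U$, with moduli at most $rH^{22}\le Q$ and with coefficients of total size $O(r^C)$.

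Now cut the range of $U$ into cubes of side $T/H^{12}$, and replace $\mathcal I$ by a constant on each. This costs $O(\eta^{-3}T^{16}/H)$. The sum of $a(u)\overline{a(u')}$ over the part of a residue class in a cube factorizes, and is at most $T^{16}\cD_Q(a)^2$ in absolute value. Hence
\begin{equation}\label{e3}
\sum_{u\sim u'}a(u)\overline{a(u')}\,\mathfrak s(U)\mathcal I(U)\ll T^{16}\big(\eta^{-6}H^{-1}+r^C\cD_Q(a)^2\big).
\end{equation}
Combining \eqref{cs}, \eqref{e1}, Lemma \ref{err} and \eqref{e3} gives
\[
|S|^2\ll T^{24}(\log T)^3\big(\eta^{1/2}+r^4T^{-1}+\eta^{-16}r^{-\delta_1}+\eta^{-6}r^{-1}+r^C\cD_Q(a)^2\big).
\]
The choice $\eta=r^{-\delta_1/32}$ proves Theorem \ref{bil} for $n=4$.

\Sub{4.4 \ Completion of the proof of Theorem \ref{bil}}

Let $n\ge5$. Write $\gamma\in\Gamma_n$ as three blocks $u,v,z$ of $2$, $2$ and $n-4$ rows. Put $Y=T^{(n-4)/4}$, and let $\eta$ now be a small negative power of $Q$. Call $z$ \emph{bad} if $z\xi=0$ for some $\xi\in\bZ^n$ with $0<\|\xi\|\le\eta Y$. In that case $\zeta=\gamma\xi$ lies in $\bZ^4\times\{0\}$, and $\|\zeta\|\ll\eta YT$. By Lemma \ref{comp}(i), the bad $z$ contribute
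\[
\ll T^{n^2-n}\sum_\zeta\frac{\eta Y}{\|\zeta\|T^{n-1}}\ll\eta^4T^{n^2-n}.
\]

Fix a $z$ which occurs and is not bad. Its row lattice $L$ is primitive, and has the same covolume as the rank $4$ lattice $\{\xi\in\bZ^n:z\xi=0\}$. By Minkowski's second theorem this covolume, which is at most $Y^4$, is $\gg\eta^4Y^4$, and the second lattice has a basis $\Xi$ with $\|\Xi\|\ll\eta^{-3}Y$. The map $x\mapsto x\Xi$ identifies $\bZ^n/L$ with $\bZ^4$. For a suitably oriented $\Xi$ we have $\det\gamma=\det\binom{u\Xi}{v\Xi}$. Define
\[
a_z(\bar u)=\sum_{u\Xi=\bar u}a(u),\qquad b_z(\bar v)=\sum_{v\Xi=\bar v}b\tbinom vz .
\]
By (F$_2$) these functions are $O(\eta^{-8})$. They are supported on matrices of norm at most $T'=C\eta^{-3}T^{n/4}$. Convex sets pull back to convex sets, and a residue class modulo $\ell$ pulls back to a union of at most $\ell^{2n}$ classes. So, at the scale $T'$, we have $\cD_Q(a_z)\le Q^{2n}\cD_Q(a)$. By the case $n=4$, this $z$ contributes
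\[
\ll\eta^{-52}T^{3n}(\log T)^C\big(Q^{-\delta}+Q^C\cD_Q(a)\big).
\]
Sum over the $O(T^{n(n-4)})$ values of $z$ and take $\eta=Q^{-\delta/104}$. \qed

\Sec{Counting Prime Matrices}

\Sub{5.1 \ The classical input}

For $w\ge2$ put $P=\prod_{p\le w}p$, and let $\theta_w(k)=P/\varphi(P)$ if $(k,P)=1$ and $\theta_w(k)=0$ otherwise.

We use the fundamental lemma of the sieve [I-K, Lemma 6.3] in the following form. Suppose that for $d\mid P$ a finite sequence of integers has $g(d)X+r_d$ terms divisible by $d$. Suppose also that $g$ is multiplicative, with $g(p)\le t/p+O(p^{-2})$ and $g(p)$ bounded away from $1$. Then for $s$ large the number of terms prime to $P$ is
\begin{equation}\label{fl}
X\prod_{p\le w}(1-g(p))\big(1+O(e^{-s})\big)+O\Big(\sum_{d\mid P,\ d\le w^s}|r_d|\Big).
\end{equation}
Let $w\le\exp\sqrt{\log T}$, $\ell\le(\log T)^B$ and $\ell'=(\ell,P)$. For any interval $I\subset[-CT,CT]$, \eqref{fl} and the Siegel--Walfisz theorem give
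\begin{equation}\label{sw}
\sum_{\substack{k\in I\\ k\equiv k_0\,(\ell)}}(\theta-\theta_w)(k)
=\frac{|I|}\ell\Big(\frac{\ell\,1_{(k_0,\ell)=1}}{\varphi(\ell)}-\frac{\ell'\,1_{(k_0,\ell')=1}}{\varphi(\ell')}\Big)+O_B\Big(\frac T{(\log T)^B}\Big).
\end{equation}
The main term vanishes if $\ell\le w$.

We also use the uniform count of Nevo and Sarnak [N-S, Theorems 3.1, 3.2 and Proposition 3.4], for the norm $g\mapsto|gA|$. Let $v(T)=\vol\{g\in G_n:|gA|\le T\}$. Then $v(T)\sim cT^{n^2-n}$, and $v((1+\kappa)T)=(1+O(\kappa))v(T)$ for small $\kappa$. Uniformly in $\ell\ge1$ and $y\in\Gamma_n$,
\begin{equation}\label{ns}
\#\{\gamma\in\Gamma(\ell)y:\ |\gamma A|\le T\}=\frac{v(T)}{[\Gamma_n:\Gamma(\ell)]}+O(T^{n^2-n-\delta}).
\end{equation}

\Sub{5.2 \ Proof of Theorem \ref{orbit}}

Take $w=\exp\sqrt{\log T}$. We first show that every $\theta$ may be replaced by $\theta_w$. The difference $\prod\theta(x_{ij})-\prod\theta_w(x_{ij})$ is a sum of $n^2$ products $\prod g_{ij}(x_{ij})$. In each of them every $g_{ij}$ is $O(\log T)$, and one $g_{ij}$ equals $\theta-\theta_w$.

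Cut $\Mat_n(\bR)$ into cubes of side $\kappa T$, with $\kappa=(\log T)^{-B-n^2}$. By \eqref{ns}, the cubes that meet the boundary of $\{|x|\le T\}$ contain $O(\kappa T^{n^2-n})$ points of $\cO$, which is acceptable. Fix one of the $O(\kappa^{-n^2})$ interior cubes and write $x=\gamma A$. Membership of the cube, the condition $\gamma\equiv I\pmod{\ell_0}$, and the weight $\prod g_{ij}(x_{ij})$ are all products over the rows of $\gamma$. After an even permutation of the rows, and division by a power of $\log T$, we have a sum as in Theorem \ref{bil}, with the factor $\theta-\theta_w$ belonging to $a$.

The map $u\mapsto uA$ takes convex sets to convex sets. It takes a residue class modulo $\ell\ell_0$ onto a union of classes modulo $\ell\ell_0|m|$. Summing first over the entry that carries $\theta-\theta_w$, we see from \eqref{sw} that $\cD_Q(a)\ll(\log T)^{-B_2}$ for $Q=(\log T)^{B_1}$ and any fixed $B_1,B_2$. Taking $B_1$ large, and then $B_2$ large, Theorem \ref{bil} saves any desired power of $\log T$.

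It remains to count the $x\in\cO$, $|x|\le T$, with $\prod x_{ij}$ prime to $P$. For squarefree $d$, the condition $d\mid\prod x_{ij}$ selects at most $d^{n^2}$ cosets of $\Gamma(d\ell_0)$ in $\Gamma(\ell_0)$. By strong approximation these form a proportion $g(d)=\prod_{p\mid d}(1-\beta_p(\cO))$ of all the cosets. By \eqref{ns}, $r_d\ll d^{n^2}T^{n^2-n-\delta}$. If $p\nmid m\ell_0$, any two rows of $x$ are uniformly distributed modulo $p$ among linearly independent pairs. Hence
\[
\beta_p(\cO)=1-n^2/p+O(p^{-2}),
\]
and $\mathfrak S(\cO)$ converges absolutely. If some $\beta_p(\cO)$ vanishes, then so does our count for large $T$. Otherwise apply \eqref{fl} with $w^s$ a small power of $T$. In both cases
\[
\sum_{x\in\cO,\ |x|\le T}\prod\theta_w(x_{ij})=\mathfrak S(\cO)N_\cO(T)+O\big(T^{n^2-n}e^{-\delta\sqrt{\log T}}\big).
\]
This proves Theorem \ref{orbit}. \qed

\Sub{5.3 \ Proof of Theorem \ref{main}}

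The $\Gamma_n$-orbits $\cO$ in $V_{m,n}(\bZ)$ correspond, through row lattices, to the sublattices of index $|m|$ in $\bZ^n$. They all have the same function $v(T)$. So by \eqref{ns} the limit $\beta_p$ exists and is the average of the $\beta_p(\cO)$. A sublattice is determined by its $p$-adic completions, which may be chosen independently, and $\beta_p(\cO)$ depends only on the completion at $p$. Hence the average of the $\mathfrak S(\cO)$ is $\mathfrak S_{m,n}$. Summing Theorem \ref{orbit} over the orbits gives the weighted form of Theorem \ref{main}.

By Lemma \ref{comp}(ii), only $O(T^{n^2-n}(\log T)^{-n^2-1})$ of the matrices have an entry smaller than $T(\log T)^{-2n^2-2}$ in absolute value. For all other prime matrices, $\theta(x_{ij})=\log T+O(\log\log T)$. This gives the asymptotic formula.

Finally, $\beta_p>0$ if and only if some matrix over $\bZ_p$ with unit entries has determinant $m$. Since a row can be scaled by a unit, only the valuation of the determinant matters. For $p=2$, subtracting the first row from the others shows that $2^{n-1}\mid m$ is necessary. Conversely, the matrix with diagonal $1,1+t_2,\dots,1+t_n$ and all other entries $1$ has determinant $t_2\cdots t_n$. Taking the $t_i$ to be powers of $p$, all even if $p=2$, gives unit entries and every valuation required. \qed

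\Sec{Prime Matrices of Size Three}

The upper bound in Theorem \ref{three} is \eqref{upper}. For the lower bound we begin with a matrix whose first row is prime, and add small multiples of this row to the other two.

Let $X$ be a large integer and put $L=\log X$, $w=L^{13}$, $R=w^{2s}$, where $s$ is a large absolute integer. Let $\mathcal P$ be the set of vectors whose coordinates are three distinct primes in $(X/2,X]$. Call $(x,y)\in\mathcal P\times\bZ^3$ \emph{admissible} if, for each of $p=2,3$, some $y+tx$ has no coordinate divisible by $p$.

\begin{Lem}\label{lines}
Fix $C_0\geq1$. For all but $O(X^6L^{-7})$ admissible pairs with $\|y\|\le C_0X$, there is a $t$ with $1\le t\le R$ such that all coordinates of $y+tx$ are prime.
\end{Lem}

\begin{proof}
For an admissible pair and $p\le w$, at most $\min(3,p-1)$ classes of $t$ make $p$ divide $\prod_i(y_i+tx_i)$. So $\sum_{t\le R}\prod_i\theta_w(y_i+tx_i)\gg R$ by \eqref{fl}. It is therefore enough to show that
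\begin{equation}\label{v3}
\sum_{x,y\in[-C_0X,C_0X]^3}\Big|\sum_{t\le R}\prod_{i=1}^3g_i(y_i+tx_i)\Big|^2\ll R^2X^6L^6/w
\end{equation}
whenever each $g_i$ is $\theta$, $\theta_w$ or $\theta-\theta_w$, and at least one is $\theta-\theta_w$.

Expand the square as a sum over $t,t'$. The terms $t=t'$ give $O(RX^6L^6)$. For $t\ne t'$ the sum over $x,y$ is a product of three sums, each $O(X^2L^2)$. In the one with $g_i=\theta-\theta_w$, fix $k=y_i+tx_i$. Then $y_i+t'x_i$ runs over the integers in an interval that are congruent to $k$ modulo $\ell=|t-t'|$. Apply \eqref{sw} with $T=RX$; the error terms are negligible. Since $\ell$ has at most $2s$ prime factors greater than $w$, the bracket in \eqref{sw} is $O(L/w)$ unless one of these primes divides $k$. That happens for $O(X^2/w)$ pairs $(x_i,y_i)$, and the bracket is then $O(L)$. So this sum is $O(X^2L^2/w)$, and \eqref{v3} follows.
\end{proof}

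\begin{proof}[Proof of Theorem \ref{three}]
Fix $x\in\mathcal P$, and count the $y\in[1,X]^3$ for which $x\wedge y$ is divisible by a prime $p$. For $p\le X$ there are at most $X(X/p+1)^2$. The primes $p>X$ account for $O(X^2)$ in all: unless $x_1y_2=x_2y_1$, the pair $y_1,y_2$ determines $p$, and then $y_3$. Since $\sum_pp^{-2}<0.46$, at least $X^3/2$ of the $y$ make $x\wedge y$ primitive. Each such pair has a completion to an element of $\Gamma_3$, and after reduction modulo $x$ and $y$ the third row $z$ has norm $O(X)$. We obtain $\gg X^6L^{-3}$ matrices $\gamma\in\Gamma_3$ of norm $O(X)$ with first row in $\mathcal P$.

A pair $(x,y)$ fails to be admissible at $3$ exactly when the three ratios $y_i/x_i$ are distinct modulo $3$. In $\mathbb F_3^3/\langle x\rangle$ such $y$ are the nonzero points of a single line. So at most one of the rows $y,z$ fails, and if one does we replace it by $y+z$. This reduces the number of matrices by a factor of at most $3$. Since $4\mid m$, the pairs $(x,2y)$ and $(x,\frac m2z)$ are now admissible at both $2$ and $3$.

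By Lemma \ref{lines} and Lemma \ref{comp}(ii), one of these two pairs is exceptional for only $O(X^6L^{-7/2})$ of our matrices. For each of the others there are $t,t'\le R$ such that the rows
\[
x,\qquad 2y+tx,\qquad \tfrac m2z+t'x
\]
form a prime matrix of determinant $m$ and norm $O(RX)$. Each prime matrix arises $O(1)$ times, because $\|y\|,\|z\|\ll\|x\|$. Taking $X$ to be a small multiple of $T(\log T)^{-26s}$ gives $\pi_{m,3}(T)\gg T^6(\log T)^{-156s-3}$.
\end{proof}

\begin{thebibliography}{B-S-T}
\small
\bibitem[B-S-T]{} T. Browning, E. Sofos and J. Ter\"av\"ainen, Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1, preprint (2022).
\bibitem[C-M]{} B. Cook and \'A. Magyar, Diophantine equations in the primes, Invent. Math. 198 (2014).
\bibitem[C-H-H]{} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, J. Reine Angew. Math. 387 (1988).
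\bibitem[D-Y]{} Y. Diao and S. Yamagishi, Prime points on smooth hypersurfaces, arXiv:2610.09735.
\bibitem[D-R-S]{} W. Duke, Z. Rudnick and P. Sarnak, Density of integer points on affine homogeneous varieties, Duke Math. J. 71 (1993).
\bibitem[E-M]{} A. Eskin and C. McMullen, Mixing, counting, and equidistribution in Lie groups, Duke Math. J. 71 (1993).
\bibitem[G-K]{} K. Golubev and A. Kamber, On Sarnak's density conjecture and its applications, Forum Math. Sigma 11 (2023).
\bibitem[Gr]{} B. Green, Quadratic forms in 8 prime variables, preprint (2021).
\bibitem[G-M]{} L. Grimmelt and J. Merikoski, Twisted correlations of the divisor function via discrete averages of $SL_2(\bR)$ Poincar\'e series, preprint (2024).
\bibitem[H-N]{} T. Horesh and A. Nevo, Prime points in orbits: some instances of the Bourgain--Gamburd--Sarnak conjecture, arXiv:1707.04746.
\bibitem[I-K]{} H. Iwaniec and E. Kowalski, Analytic Number Theory, Amer. Math. Soc., 2004.
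\bibitem[K-W]{} G. Kotsovolis and K. Woo, Prime number theorems for polynomials from homogeneous dynamics, arXiv:2312.11445.
\bibitem[L-Z]{} J. Liu and L. Zhao, On forms in prime variables, arXiv:2105.12956.
\bibitem[N-S]{} A. Nevo and P. Sarnak, Prime and almost prime integral points on principal homogeneous spaces, Acta Math. 205 (2010), 361--402. Numbering as in arXiv:0902.0692.
\bibitem[Sa]{} P. Sarnak, Letter to S. D. Miller and N. Talebizadeh Sardari on optimal strong approximation (2015).
\bibitem[S-X]{} P. Sarnak and X. Xue, Bounds for multiplicities of automorphic representations, Duke Math. J. 64 (1991).
\bibitem[Se]{} A. Selberg, On the estimation of Fourier coefficients of modular forms, Proc. Sympos. Pure Math. 8 (1965).
\bibitem[S-S]{} A. Skorobogatov and E. Sofos, Schinzel Hypothesis on average and rational points, Invent. Math. 231 (2023).
\end{thebibliography}

\end{document}
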